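\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\proj}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Ll}{\langle}
\newcommand{\Rr}{\rangle}
\newcommand{\mcl}{\mathcal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Well-posedness of 3D NSE with additive noise]
{Global well-posedness of the 3D stochastic Navier-Stokes equations driven by a rough additive noise of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

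\begin{abstract}
We construct a profile $g$, lying in $H^{-s}$ for all $s>1$, such that the 3D Navier-Stokes equations with the additive noise $g\,dW_t$, where $W$ is one real Brownian motion, are almost surely globally well posed for all smooth initial data and forces. The solutions with truncated noise are regular and converge pathwise to a Markov process, without renormalization or selection. The proof uses iterated homogenization.
\end{abstract}
\maketitle

\section{Introduction}

The ergodic theory of the 3D stochastic Navier-Stokes equations (SNS) with additive noise was developed without a well-posedness theorem. Da Prato and Debussche \cite{DPD03}, Debussche and Odasso \cite{DO06} and Flandoli and Romito \cite{FR08} constructed Markov solutions by compactness or selection. Albeverio, Debussche and Xu \cite{ADX} proved exponential mixing for such a solution when finitely many modes are not forced. Behind these works is the question whether an additive noise can make the equation well posed, so that nothing has to be selected. It is recorded as open in \cite[Section 1.1]{FL21}.

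The known regularization results use noises which depend on the solution. Linear and superlinear It\^o noises are treated in \cite{GV14,BMX25,BK26}, among others. For transport noise, Flandoli and Luo \cite{FL21} (on the vorticity) and Agresti \cite{Ag26} (on the velocity) obtain global regularity with high probability, with a strong noise chosen according to a bound on the data. For additive noise, analytically weak solutions are not unique in law \cite{HZZ24}. With space-time white noise there is a local theory \cite{ZZ15}, and the known global solutions are not unique \cite{HZZ23}. Without noise, a smooth force can produce a singularity; see Lei and Ren \cite{LR26}, who simplify a construction announced by OpenAI.

In this paper we give a positive answer for a noise which is white in time and rough in space. We construct one distribution $g$ for which
\begin{equation}\label{e:SNS}
du+[Au+B(u)]\,dt=F\,dt+g\,dW_t,\qquad u(0)=u_0,
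\end{equation}
is globally well posed on the torus \emph{with probability one, for all smooth $u_0$ and $F$ at once}. Here $W$ is a real Brownian motion. The noise is more regular than space-time white noise, which has values in $H^{-s}$ only for $s>3/2$. It can be taken so weak that it hardly changes a prescribed bounded family of regular deterministic flows. We know of no earlier result of this kind for an additive Wiener noise.

The usual mechanism, a large eddy viscosity (\cite{FL21,Ag26}, and \cite{DP22} for a two-scale system with additive noise), does not lead to such a statement. To treat all data one must add infinitely many layers of noise, and their viscosities would sum to infinity. We show instead that a layer of noise can act as an arbitrarily small \emph{hyperviscosity}, while leaving the viscosity unchanged. This takes four steps.
\begin{enumerate}
\item The Reynolds stress of a high frequency noise acts as any prescribed steady force.
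\item A steady force maintains triads of small waves, which act on larger scales as any prescribed first order operator in divergence form with symmetric stress.
\item Oscillating first order operators produce an odd viscosity of any size.
\item A large oscillating odd viscosity produces a fourth order dissipation.
\end{enumerate}
Each layer makes the equation with the previous layers regular on a larger set of data, and perturbs it very little where it was already regular. The Borel-Cantelli lemma then gives the result.

Several ingredients are borrowed. Step (1) follows the use of oscillations in \cite{AS05,DS13}. The effect in step (2) is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS87}; see also \cite{DF91}. Odd viscosity is discussed in \cite{Av98}. Our correctors are those of periodic homogenization \cite{BLP78}, and the idea of describing which operators are limits of second order systems is that of Camar-Eddine and Seppecher \cite{CS03}. Tangential Sobolev norms were used for the Navier-Stokes equations in \cite{If99}, and partial hyperdissipation in \cite{YJW19}. That a divergent Wick constant changes the limit equation is known from \cite{HRW12}.

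Let us also say what is not proved. The profile $g$ is specially designed and is not in $L^2$, so the question remains open for trace class noises such as those of \cite{ADX}. As usual for singular equations, the solution is a distribution and is unique as the limit of classical solutions. We prove this for dyadic Fourier truncations, not for arbitrary mollifiers. We do not study the ergodicity of the limit process.

Section \ref{s:Pre} contains the notations and the main results. In Section \ref{s:Key} we show that a steady force can act as a hyperviscosity, using a lemma on first order operators. That lemma and step (1) are proved in Section \ref{s:Small}. The main theorems follow in Section \ref{s:Proof}, and the appendix contains the algebraic calculations and two technical lemmas.

\section{Preliminary and main results}\label{s:Pre}

\subsection{Notations}
Let $\T^3=(\R/2\pi\Z)^3$. We denote by $H^s$ the Sobolev space of real, divergence free fields with zero mean, by $|\cdot|_s$ its norm, and by $|\cdot|$ and $\Ll\cdot,\cdot\Rr$ the norm and inner product of $L^2$. Let $\proj$ be the Leray projection, which annihilates constants, and put
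$$A=-\Delta,\qquad B(u)=\proj\dv(u\otimes u).$$
Other values of the viscosity are obtained by scaling. We further use the following notations.
\begin{itemize}
\item $(\nabla u)_{kl}=\p_lu_k$ and $(\dv\sigma)_i=\sum_j\p_j\sigma_{ij}$. $\Sym$ is the space of symmetric $3\times3$ matrices, and $Z:Z'=\sum Z_{ij}Z'_{ij}$.
\item $u_h=(u_1,u_2,0)$, $Ju=(-u_2,u_1,0)$ and $\Delta_h=\p_1^2+\p_2^2$.
\item $\Pi_n$ is the projection on the Fourier modes $|k|\le2^n$. The \emph{spectrum} of a field is the support of its Fourier transform.
\item $\PP$ is the Wiener measure, and $\theta_sW=W_{s+\cdot}-W_s$.
\item $\mcl D(R)$ is the set of data $(u_0,F)$ with $|u_0|_4\le R$ and $\|F\|_{L^\infty(0,\infty;H^7)}\le R$.
\end{itemize}
Forces which are only locally bounded in time are covered by cutting them off after the time under consideration. A \emph{strong solution} on $[0,T]$ is a solution in $C([0,T];H^3)\cap L^2(0,T;H^4)$. We consider the equation with truncated noise,
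\begin{equation}\label{e:Trunc}
du_n+[Au_n+B(u_n)]\,dt=F\,dt+\Pi_ng\,dW_t,\qquad u_n(0)=u_0,
\end{equation}
and the Galerkin approximation
\begin{equation}\label{e:Gal}
dX_n+[AX_n+\Pi_nB(X_n)]\,dt=\Pi_nF\,dt+\Pi_ng\,dW_t,\qquad X_n(0)=\Pi_nu_0 .
\end{equation}

\subsection{Main results}

\begin{thm}\label{t:Main1}
There exist $g\in\bigcap_{s>1}H^{-s}$, integers $n_j\uparrow\infty$ and a set $\Omega_0$ with $\PP(\Omega_0)=1$, such that the following holds for all $W\in\Omega_0$ and $R,T>0$.
\begin{enumerate}
\item For all sufficiently large $n$, equation \eqref{e:Trunc} has a unique strong solution on $[0,T]$ for every $(u_0,F)\in\mcl D(R)$. The whole sequence $u_n$ converges in $C([0,T];H^{-1})$, uniformly on $\mcl D(R)$. The limit $u$ is adapted, and it is continuous on $\mcl D(R)$ for the topology of $H^3\times L^1(0,T;H^6)$.
\item The limit solves \eqref{e:SNS}: in $H^{-3}$, for all $t\le T$,
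$$u(t)+\int_0^tAu\,ds+\lim_{j\to\infty}\int_0^tB(\Pi_{n_j}u)\,ds=u_0+\int_0^tF\,ds+gW_t .$$
\item The Galerkin approximations $X_{n_j}$ converge to $u$ in $C([0,T];H^{-1})$.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:Main2}
Given $\delta,R_0,T_0>0$, the profile in Theorem \ref{t:Main1} can be chosen with the following further properties.
\begin{enumerate}
\item There are measurable maps $\Phi_t$ such that, for $W\in\Omega_0$, all data and all $s,t\ge0$,
$$u(s+t)=\Phi_t\big(u(s),F(s+\cdot),\theta_sW\big).$$
Thus $u$ is a Markov process in $H^{-1}$, time homogeneous if $F$ is constant.
\item $|g|_{-1-\delta}\le\delta$. Moreover, let $\mcl D_0$ be the set of data in $\mcl D(R_0)$ for which the equation without noise has a strong solution $u^0$ on $[0,T_0]$ with $\sup_t|u^0(t)|_3\le R_0$. Then
$$\PP\Big(\sup_{\mcl D_0}\ \sup_{t\le T_0}|u(t)-u^0(t)|_{-1}\le\delta\Big)\ge1-\delta .$$
\end{enumerate}
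\end{thm}

\begin{rem}
The construction may start from any trigonometric polynomial instead of $0$. Hence the profiles satisfying Theorem \ref{t:Main1} are dense in $H^{-s}$ for each $s>1$.
\end{rem}

\subsection{Auxiliary equations}
Fix $T>0$ and let $\mcl Y_T$ be the space of pairs $(u_0,\Gamma)\in H^3\times C([0,T];H^6)$ with $\Gamma(0)=0$. The path $\Gamma$ will contain $F$ and the layers of noise already constructed. We denote by $(L,f)$ the equation
\begin{equation}\label{e:Aux}
du+[Lu+B(u)]\,dt=f\,dt+d\Gamma,\qquad u(0)=u_0,
\end{equation}
where $f$ is a smooth, time independent, divergence free field with zero mean. The operator $L$ is one of
$$L_{a,\alpha}u=Au-\proj\dv(a\nabla u)+\proj\dv(\alpha u),\qquad L^\mu u=Au+\mu\proj\Delta_h^2u_h\quad(\mu>0).$$
Here $a(x):\R^{3\times3}\to\Sym$ and $\alpha(x):\R^3\to\Sym$ are linear maps, smooth in $x$, and $Z:a(x)Z\ge-\frac12|Z|^2$. Terms of $a$ or $\alpha$ with values in $\R\,Id$ are gradients after taking the divergence, so they do not change the operator. Let $\Reg(L,f)\subset\mcl Y_T$ be the set of pairs for which \eqref{e:Aux} has a strong solution on $[0,T]$. The next lemma is standard; see the appendix.

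\begin{lem}\label{l:Local}
Equation \eqref{e:Aux} has a unique maximal strong solution. It exists on $[0,T]$ if, on its interval of existence, $\int\|u\|_{L^\infty}^2dt<\infty$ or $\|u\|_{L^4}$ is bounded. The set $\Reg(L,f)$ is open, and on it $u\in C([0,T];H^3)$ depends continuously on $(u_0,\Gamma)$. If $u_0$ and $\Gamma$ are smooth, then $u$ is smooth in $(t,x)$.
\end{lem}

\begin{defn}
A \emph{test set} is a compact set $\mcl K\subset\mcl Y_T$ on which $\Gamma$ is bounded in $C^{1/3}([0,T];H^6)$. An equation $E$ is \emph{approximated} by a family of equations if, for every $T$, every test set $\mcl K\subset\Reg(E)$ and every $\e>0$, the family contains an equation $E'$ such that $\mcl K\subset\Reg(E')$ and the solutions of $E$ and $E'$ satisfy
$$\sup_{\mcl K}\ \sup_{t\le T}|u(t)-u'(t)|_{-1}\le\e .$$
We call $E$ \emph{attainable} if it is approximated by the steadily forced Navier-Stokes equations $(A,f)$.
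\end{defn}

An equation approximated by attainable equations is clearly attainable.

\section{Hyperviscosity from a steady force}\label{s:Key}

The aim of this section is the following theorem.

\begin{thm}\label{t:Key}
For every $\mu>0$ the equation $(L^\mu,0)$ is attainable.
\end{thm}

It is useful because of the next lemma, which is proved in the appendix.

\begin{lem}\label{l:Hyper}
$\Reg(L^\mu,0)=\mcl Y_T$. On every compact subset of $\Reg(A,0)$, the solutions of $(L^\mu,0)$ converge to those of $(A,0)$ uniformly in $C([0,T];H^0)$ as $\mu\to0$.
\end{lem}

For $\xi\in\Z^3\setminus\{0\}$ and $p,m\in\xi^\perp$ with $p\ne0$, define the \emph{elementary tensor}
$$E_{\xi,p,m}Z=(\xi\cdot Zm)\,p\otimes p .$$
With $D_1=e_1\otimes e_1-e_2\otimes e_2$ and $D_2=e_1\otimes e_2+e_2\otimes e_1$, the odd viscosity tensor is
$$a_{\rm odd}Z=(D_1:Z)D_2-(D_2:Z)D_1 .$$
It satisfies $Z:a_{\rm odd}Z=0$, and for functions $b$ of $x_3$ alone a direct calculation gives
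\begin{equation}\label{e:Odd}
\dv(b\,a_{\rm odd}\nabla u)=b\,J\Delta_hu .
\end{equation}
Theorem \ref{t:Key} rests on three lemmas. The first is proved in Section \ref{s:Small}, the other two below.

\begin{lem}\label{l:First}
$(L_{0,\alpha},f)$ is attainable for all $\alpha$ and $f$.
\end{lem}

\begin{lem}\label{l:Second}
For every $\Lambda>0$ and every elementary tensor $E$ there is $c_0>0$ with the following property. Suppose that $\|a\|_{L^\infty}\le\Lambda$, that $Z:aZ\ge-\frac14|Z|^2$, and that $(L_{a,\alpha},f)$ is attainable for all $\alpha,f$. If $c$ is a smooth function with $\|c\|_{L^\infty}\le c_0$, then $(L_{a+cE,\alpha},f)$ is attainable for all $\alpha,f$.
\end{lem}

\begin{lem}\label{l:Fourth}
Let $b_N=\sqrt{2\mu}\,N\cos(Nx_3)$. Then $(L^\mu,0)$ is approximated by the equations $(L_{b_Na_{\rm odd},0},0)$, $N\in\mathbb N$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:Key}]
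Fix $N$ and put $b=b_N$. By Lemma \ref{l:Span}, $a_{\rm odd}=\sum_{i=1}^I\lambda_iE_i$ with elementary $E_i$, up to a tensor with values in $\R\,Id$. For a large integer $M$ consider
$$a_{l,i}=\frac lM\,b\,a_{\rm odd}+\frac bM\sum_{i'\le i}\lambda_{i'}E_{i'},\qquad0\le l\le M,\quad0\le i\le I .$$
These tensors are bounded by $\Lambda=\|b\,a_{\rm odd}\|_{L^\infty}+1$ and satisfy $Z:a_{l,i}Z\ge-\frac14|Z|^2$. The increments $\lambda_ib/M$ are smaller than the corresponding constants $c_0$, and $a_{l,I}$ defines the same operators as $a_{l+1,0}$. Starting from Lemma \ref{l:First} and applying Lemma \ref{l:Second} $MI$ times, we find that $(L_{b\,a_{\rm odd},0},0)$ is attainable. Lemma \ref{l:Fourth} concludes the proof.
\end{proof}

Lemmas \ref{l:Second} and \ref{l:Fourth} are proved by the same scheme. We want to approximate $(L,f)$ by $(L_N,f)$ on a test set $\mcl K\subset\Reg(L,f)$. Let $\eta>0$ be small. By compactness and Lemma \ref{l:Local} there are finitely many smooth pairs $(\bar u_0,\bar\Gamma)\in\Reg(L,f)$ such that each point of $\mcl K$ is within $\eta$ of one of them, and the corresponding solutions $u,\bar u$ of $(L,f)$ are within $\eta$ in $C([0,T];H^3)$. In particular $\bar u$ is bounded in this space independently of $\eta$. For each $\bar u$ we shall define a smooth corrector $\chi_N$, and we put
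$$\mcl R_N=\p_t\chi_N+L_N(\bar u+\chi_N)-L\bar u+B(\bar u+\chi_N)-B(\bar u).$$
Let $u_N$ be the maximal solution of $(L_N,f)$ with data $(u_0,\Gamma)$, and let $d=\Gamma-\bar\Gamma$. Then $r=u_N-\bar u-\chi_N-d$ solves
\begin{equation}\label{e:Rem}
\p_tr+L_Nr=-L_Nd-\big[B(\bar u+\chi_N+d+r)-B(\bar u+\chi_N)\big]-\mcl R_N ,
\end{equation}
with $r(0)=u_0-\bar u_0-\chi_N(0)$. Below, constants $C$ are independent of $\eta$ and $N$, while $o(1)$ and $O(\cdot)$ refer to $N\to\infty$ with $\eta$ fixed. We often use that a smooth field multiplied by $e^{iN\zeta\cdot x}$, $\zeta\ne0$, is $O(N^{-1})$ in the Sobolev norm of order $-1$.

\begin{proof}[Proof of Lemma \ref{l:Second}]
Let $E=E_{\xi,p,m}$ and $\ell=\xi\times p$. Choose $\Sigma\in\Sym$ with $\Sigma\xi=0$ and $\Sigma\ell=m$; this is possible since $\ell,m\in\xi^\perp$. Let $\sigma(x):\xi^\perp\to\xi^\perp$ map $\psi$ to the projection of $|\xi|^2\psi+(a(x)(\psi\otimes\xi))\xi$ on $\xi^\perp$. As $\psi\cdot\sigma\psi\ge\frac34|\xi|^2|\psi|^2$, this map is invertible. For a constant $\vartheta>0$ define
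\begin{align*}
\beta y&=\vartheta\,(\sigma^{T}\ell\cdot y)\,p\otimes p+2\vartheta^{-1}c\,(\xi\cdot y)\,\Sigma,\\
\tilde\alpha y&=\alpha y+(m\cdot\nabla c)(\xi\cdot y)\,p\otimes p .
\end{align*}
Note that $(\beta y)\xi=0$ for all $y$. We take $L=L_{a+cE,\alpha}$ and
$$L_N=L_{a,\tilde\alpha}+S_N,\qquad S_Nu=\proj\dv\big(N\cos(N\xi\cdot x)\beta u\big).$$
The equations $(L_N,f)$ are attainable by hypothesis.

\emph{Uniform bounds.} Write $N\cos(N\xi\cdot x)=D\sin(N\xi\cdot x)$ with $D=|\xi|^{-2}\xi\cdot\nabla$. Integrating by parts twice and using $(\beta u)\xi=0$, we get for divergence free $\varphi$
$$\Ll S_Nu,\varphi\Rr=\int\sin(N\xi\cdot x)\big[D(\beta u):\nabla\varphi-\dv(\beta u)\cdot D\varphi\big]dx .$$
This is at most $C_\xi(\|\beta\|_{L^\infty}|\nabla u|+\|\nabla\beta\|_{L^\infty}|u|)|\nabla\varphi|$, whether or not $u$ is divergence free. Choose first $\vartheta$ and then $c_0$, depending only on $\Lambda$ and $E$, so that $C_\xi\|\beta\|_{L^\infty}\le\frac14$ and $c_0|E|\le\frac14$. Then $L_N:H^1\to H^{-1}$ is bounded and $\Ll L_Nu,u\Rr\ge\frac14|\nabla u|^2-C|u|^2$, uniformly in $N$. Such an operator generates an analytic semigroup on $H^{-1}$ with domain $H^1$, with bounds depending only on these constants \cite[Section 3.6]{Ta79}. By interpolation, for $t\le T$,
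\begin{equation}\label{e:Semi}
|e^{-tL_N}\varphi|_{3/4}\le C\min\big(|\varphi|_{3/4},\,t^{-7/8}|\varphi|_{-1}\big).
\end{equation}

\emph{The corrector.} The field $\dv(\beta\bar u)$ is orthogonal to $\xi$ at every point. Put
$$\psi=\sigma^{-1}\dv(\beta\bar u),\qquad\tilde\chi=-N^{-1}\cos(N\xi\cdot x)\psi,\qquad\chi_N=\proj\tilde\chi .$$
Since $\psi\perp\xi$, the difference $\chi_N-\tilde\chi$ is $O(N^{-1})$ in the $H^1$ norm, so we may compute with $\tilde\chi$. Up to $O(N^{-1})$ in $H^{-1}$,
$$L_{a,\tilde\alpha}\chi_N+S_N\bar u=\proj\Big(N\cos(N\xi\cdot x)\big[\dv(\beta\bar u)-|\xi|^2\psi-(a(\psi\otimes\xi))\xi\big]\Big).$$
By the choice of $\psi$ the bracket equals $\phi\,\xi$ with $\phi$ a smooth function. The right hand side is thus $-\proj(\sin(N\xi\cdot x)\nabla\phi)$, which is $O(N^{-1})$ in $H^{-1}$. Next, since $(\beta\psi)\xi=0$,
$$S_N\tilde\chi=-\tfrac12\proj\dv(\beta\psi)-\tfrac12\proj\big(\cos(2N\xi\cdot x)\dv(\beta\psi)\big).$$
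From $\xi\cdot\psi=0$ and $p\cdot\ell=0$ we obtain
$$\beta\psi=\vartheta\,\big(\ell\cdot\dv(\beta\bar u)\big)\,p\otimes p=2\,\big[m\cdot\nabla(c\,\xi\cdot\bar u)\big]\,p\otimes p .$$
Hence $L_N(\bar u+\chi_N)=L\bar u+O(N^{-1})$ in $H^{-1}$. Therefore $\sup_t|\mcl R_N|_{-1}=o(1)$, and also $\sup_t|\chi_N|_{3/4}=o(1)$.

\emph{Conclusion.} We have $H^{3/4}\subset L^4$ and $|B(v+w)-B(v)|_{-1}\le C(\|v\|_{L^4}+\|w\|_{L^4})\|w\|_{L^4}$. As long as $|r|_{3/4}\le1$, \eqref{e:Rem} and \eqref{e:Semi} give
$$|r(t)|_{3/4}\le C\eta+o(1)+C\int_0^t(t-s)^{-7/8}|r(s)|_{3/4}\,ds .$$
By the singular Gronwall inequality, $|r|_{3/4}\le C\eta+o(1)$ on the whole interval of existence, if $\eta$ is small and $N$ is large. By Lemma \ref{l:Local}, $u_N$ exists on $[0,T]$, and $|u_N-u|_{-1}\le C\eta+o(1)$ uniformly on $\mcl K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:Fourth}]
Let $\kappa=\sqrt{2\mu}$ and $L=L^\mu$. By \eqref{e:Odd}, $L_N=A-\kappa N\proj\cos(Nx_3)J\Delta_h$. We use the tangential norms
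$$\|v\|_*^2=\sum_{i+j\le2}|\p_1^i\p_2^jv|^2,\qquad\|v\|_{*,-1}=\|A^{-1/2}v\|_* .$$
The operator $\cos(Nx_3)J\Delta_h$ is skew-symmetric and commutes with $\p_1,\p_2$. Hence $\Ll L_Nr,r\Rr_*=\|\nabla r\|_*^2$. Writing $N\cos(Nx_3)=\p_3\sin(Nx_3)$, we also see that $\|L_Nd\|_{*,-1}\le C|d|_6\le C\eta$.

Put $\tilde\chi=\kappa N^{-1}\cos(Nx_3)J\Delta_h\bar u$ and $\chi_N=\proj\tilde\chi$. Since $\tilde\chi$ is horizontal, $\chi_N-\tilde\chi$ and its horizontal derivatives are $O(N^{-2})$ in $L^2$. The terms of size $N$ in $A\chi_N$ and in $L_N\bar u$ cancel. Moreover, as $J^2v=-v_h$,
$$-\kappa N\cos(Nx_3)J\Delta_h\tilde\chi=\mu\,(1+\cos(2Nx_3))\,\Delta_h^2\bar u_h .$$
It follows that $\sup_t\|\mcl R_N\|_{*,-1}=o(1)$.

Let $\|v\|_\sharp=\sup_{x_3}\|v(\cdot,x_3)\|_{H^2(\T^2)}$. Since $H^2(\T^2)$ is an algebra, $\|v\otimes w\|_*\le C\|v\|_\sharp\|w\|_*$. We have $\|\bar u+\chi_N+d\|_\sharp\le C+o(1)$, and Agmon's inequality in $x_3$ gives $\|r\|_\sharp^2\le C\|r\|_*\|\nabla r\|_*$. For large $N$ the $\|\cdot\|_{*,-1}$ norm of the bracket in \eqref{e:Rem} is therefore at most
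$$C\big(\eta+\|r\|_*+\|r\|_*^{3/2}\|\nabla r\|_*^{1/2}\big).$$
Testing \eqref{e:Rem} with $r$ and using Young's inequality,
$$\frac d{dt}\|r\|_*^2+\|\nabla r\|_*^2\le C\big(\|r\|_*^2+\|r\|_*^6+\eta^2\big)+o(1),\qquad\|r(0)\|_*\le C\eta+o(1).$$
So $\sup_t\|r\|_*^2+\int\|\nabla r\|_*^2dt\le C\eta^2+o(1)$ on the interval of existence, if $\eta$ is small and $N$ is large. Since $\|r\|_{L^\infty}\le C\|\nabla r\|_*$, Lemma \ref{l:Local} shows that $u_N$ exists on $[0,T]$. Finally $|u_N-u|\le C\eta+o(1)$ uniformly on $\mcl K$.
\end{proof}

\section{Forcing at small scales}\label{s:Small}

\subsection{Some preliminaries on H\"older spaces}
Let $\|\cdot\|_s$ be the norm of the Besov space $B^s_{\infty,\infty}$. We use the following facts, for which see \cite[Chapter 2]{BCD11}. The projection $\proj$ is bounded in these spaces, and $\|e^{t\Delta}\varphi\|_{s'}\le Ct^{-(s'-s)/2}\|\varphi\|_s$ for $s\le s'$, $t\le T$. We have
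$$\|\varphi\|_{L^\infty}^2\le C\|\varphi\|_{-3/4}\|\varphi\|_{3/4},\qquad\|\varphi\psi\|_{-1/8}\le C\|\varphi\|_{-1/8}\|\psi\|_{3/4},\qquad|\varphi|_{-1}\le C\|\varphi\|_{-3/4}.$$
If the spectrum of $\varphi$ lies in an annulus $|k|\sim N$, then $\|\varphi\|_s\le CN^s\|\varphi\|_{L^\infty}$ and $\|e^{t\Delta}\varphi\|_{L^\infty}\le Ce^{-N^2t/C}\|\varphi\|_{L^\infty}$. Put
$$\|y\|_{X_\tau}=\sup_{t\le\tau}\big(\|y(t)\|_{-3/4}+t^{3/4}\|y(t)\|_{3/4}\big),\qquad\mcl IG(t)=\int_0^te^{(t-s)\Delta}G(s)\,ds .$$
Then $\|y(t)\|_{L^\infty}\le Ct^{-3/8}\|y\|_{X_t}$, and the heat estimates give
\begin{equation}\label{e:Duh}
\|\mcl IG\|_{X_\tau}\le C\sup_{t\le\tau}t^{3/4}\|G(t)\|_{-9/8} .
\end{equation}
For a continuous path $\Gamma$ starting at $0$, integration by parts defines
\begin{equation}\label{e:Conv}
\mcl I\dot\Gamma(t)=e^{t\Delta}\Gamma(t)-\int_0^t\Delta e^{(t-s)\Delta}(\Gamma(t)-\Gamma(s))\,ds .
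\end{equation}

\begin{lem}\label{l:Stab}
Let $\mcl K\subset\Reg(L_{0,\alpha},f)$ be compact. For every $\e>0$ there is $\delta'>0$ with the following property. Let $(u_0,\Gamma)\in\mcl K$ have solution $u$, let $\tau\le T$, and suppose that $y\in C([0,\tau];H^3)$ satisfies
$$y=e^{t\Delta}y(0)+\mcl I\big(f-\proj\dv(y\otimes y+\alpha y)\big)+\mcl I\dot\Gamma+\rho,$$
where $\|y(0)-u_0\|_{-3/4}\le\delta'$ and $\|\rho\|_{X_t}\le\delta'(1+\|y\|_{X_t})^2$ for all $t\le\tau$. Then $\|y-u\|_{X_\tau}\le\e$.
\end{lem}

\begin{proof}
The difference $r=y-u$ satisfies
$$r+\mcl I\proj\dv(r\otimes u+u\otimes r+\alpha r)=e^{t\Delta}r(0)-\mcl IB(r)+\rho .$$
Insert the weight $e^{-\lambda t}$ in the norm of $X_\tau$. Since $u$ is bounded uniformly on $\mcl K$, the integral operator on the left then has norm at most
$$C\sup_{t\le T}\int_0^te^{-\lambda(t-s)}\big[(t-s)^{-1/8}+t^{3/4}(t-s)^{-7/8}\big]s^{-3/8}ds\le C\lambda^{-1/16}.$$
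Fix $\lambda$ so that this is at most $\frac12$. By \eqref{e:Duh} we get $\|r\|_{X_t}\le C(\delta'+\|r\|_{X_t}^2)$ for all $t\le\tau$. The left hand side is continuous in $t$ and is at most $\delta'$ at $t=0$. Hence it stays below $2C\delta'$ when $\delta'$ is small.
\end{proof}

\subsection{Steady triads and proof of Lemma \ref{l:First}}
Let $e,c\in\Z^3\setminus\{0\}$ be orthogonal, let $b$ be a real trigonometric polynomial, and put
\begin{equation}\label{e:Alpha}
\alpha'y=b(x)\,(c\cdot y)\,e\otimes e .
\end{equation}
We shall prove that, for any $\alpha$ and $f$, the equation $(L_{0,\alpha+\alpha'},f)$ is approximated by equations $(L_{0,\alpha},f_N)$. This suffices. Indeed, by induction and Lemma \ref{l:Span}, $(L_{0,\tilde\alpha},f)$ is then attainable whenever the coefficients of $\tilde\alpha$ are trigonometric polynomials. Such $\tilde\alpha$ approximate any smooth $\alpha$ uniformly. Lemma \ref{l:Stab}, with $\rho=\mcl I\proj\dv((\alpha-\tilde\alpha)y)$, and Lemma \ref{l:Local} then show that $(L_{0,\alpha},f)$ is attainable.

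\emph{Step 1: the steady flow.} Define
$$\xi_0=-2\,e\times c,\qquad\xi_1=e\times c+c,\qquad\xi_2=e\times c-c,\qquad\Xi=\{\pm\xi_0,\pm\xi_1,\pm\xi_2\},$$
and the real amplitudes, each orthogonal to its wave vector,
$$U_{\pm\xi_0}=-\frac{|\xi_1|^4}{8|c|^2}\,c,\qquad U_{\pm\xi_1}=e,\qquad U_{\pm\xi_2}=b(x)\,e .$$
Put
$$U=N^{2/3}\proj\sum_{\xi\in\Xi}e^{iN\xi\cdot x}U_\xi,\qquad f_N=f+AU+B(U)+\proj\dv(\alpha U).$$
The projection changes each $U_\xi$ by a trigonometric polynomial of fixed degree and of size $O(N^{-1})$. If $u_N$ solves $(L_{0,\alpha},f_N)$, then $w=u_N-U$ solves
$$\p_tw=\Delta w-\mcl Tw-\proj\dv(w\otimes w+\alpha w)+f+\dot\Gamma,\qquad\mcl Tw=\proj\dv(U\otimes w+w\otimes U).$$

\emph{Step 2: a change of variables.} Let $S$ and $S'$ be smooth radial Fourier cutoffs. The symbol of $S$ equals $1$ for $|k|\le N/40$ and $0$ for $|k|\ge N/20$. That of $S'$ equals $1$ for $|k|\le N/10$ and $0$ for $|k|\ge N/5$. Define
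$$K_1=\Delta^{-1}\mcl TS,\qquad K_2=\Delta^{-1}(1-S')\mcl TK_1,\qquad K=K_1+K_2 .$$
For large $N$, the spectrum of $Ky$ lies within distance $N/10$ of finitely many points $N\zeta$, $\zeta\in\Z^3\setminus\{0\}$. Thus $SK=0$, $K^2=0$ and $(1+K)^{-1}=1-K$. Moreover $\|K_iy\|_{L^\infty}\le CN^{-i/3}\|Sy\|_{L^\infty}$. Since $\|Sy\|_{L^\infty}\le CN^s\|y\|_{-s}$ for $s>0$, we have
\begin{equation}\label{e:Ksmall}
\|Ky\|_{L^\infty}\le CN^{-1/3}\|y\|_{L^\infty},\qquad\|Ky\|_{-s}\le CN^{-1/3}\|y\|_{-s}\quad(s>0).
\end{equation}
Put $y=(1-K)w$, so that $w=y+Ky$. By the definition of $K_1$ and $K_2$,
$$(\Delta-\mcl T)(1+K)y=\Delta y-\mcl T(1-S)y-S'\mcl TK_1y-\mcl TK_2y .$$
Consequently
\begin{equation}\label{e:y}
\p_ty=\Delta y-K\Delta y+(1-K)G+(1-K)\dot\Gamma,
\end{equation}
where
$$G=f-\proj\dv(w\otimes w+\alpha w)-\mcl T(1-S)y-S'\mcl TK_1y-\mcl TK_2y .$$

\emph{Step 3: expansion of the correctors.} Let $M$ be a Fourier multiplier which is smooth away from $0$ and homogeneous of degree $d$. Let $\phi$ be a fixed trigonometric polynomial and $\zeta\in\Z^3\setminus\{0\}$. Then
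\begin{equation}\label{e:Mod}
\big\|M(D)(e^{iN\zeta\cdot x}\phi Sy)-M(N\zeta)e^{iN\zeta\cdot x}\phi Sy\big\|_{L^\infty}\le CN^{d-3/4}\|y\|_{3/4}.
\end{equation}
Indeed, on $\phi Sy$ the operator $M(N\zeta+D)$ is the convolution with $N^{d+3}\Theta(N\cdot)$, where $\Theta$ is a Schwartz function with integral $M(\zeta)$, and $\phi Sy$ is $\frac34$-H\"older continuous. Write $\lambda_\xi=|\xi|^{-2}\xi\cdot Sy$, and let $\proj_\zeta$ be the projection on $\zeta^\perp$. Applying \eqref{e:Mod} to $\Delta^{-1}\proj\dv$ twice, we get in $L^\infty$
\begin{align}
K_1y&=-iN^{-1/3}\sum_{\xi\in\Xi}e^{iN\xi\cdot x}\lambda_\xi U_\xi+O(N^{-1/3-3/4}\|y\|_{3/4}),\label{e:K1}\\
K_2y&=-N^{-2/3}\sum_{\zeta=\xi+\xi'\ne0}e^{iN\zeta\cdot x}\frac{\lambda_{\xi'}}{|\zeta|^2}\proj_\zeta\big[(\zeta\cdot U_{\xi'})U_\xi+(\zeta\cdot U_\xi)U_{\xi'}\big]\label{e:K2}\\
&\qquad+O(N^{-2/3-3/4}\|y\|_{3/4}).\notag
\end{align}
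The second sum runs over ordered pairs in $\Xi$.

\emph{Step 4: the error terms.} We now estimate the terms of \eqref{e:y} in $\|\cdot\|_{-9/8}$. The following three bounds have an additional factor $C\|y\|_{3/4}$.
\begin{itemize}
\item $\mcl T(1-S)y$ is bounded by $N^{2/3-3/4}=N^{-1/12}$.
\item $K\Delta y$ is bounded by $N^{-9/8}N^{-1/3}N^{5/4}=N^{-5/24}$.
\item $S'\mcl TK_1y$ is bounded by $N^{1/3-3/4}$. Indeed, the main term of \eqref{e:K1} contributes the stress $-iN^{1/3}\sum_\xi\lambda_\xi(U_{-\xi}\otimes U_\xi+U_\xi\otimes U_{-\xi})$, which vanishes because $\lambda_{-\xi}=-\lambda_\xi$.
\end{itemize}
By \eqref{e:K2}, $U\otimes K_2y+K_2y\otimes U$ is a finite sum of terms $e^{iN\zeta\cdot x}\phi\,Sy$ with fixed coefficients $\phi$, up to $O(N^{-3/4}\|y\|_{3/4})$ in $L^\infty$. The terms with $\zeta\ne0$ are $O(N^{-1/8}\|y\|_{L^\infty})$ in $\|\cdot\|_{-1/8}$. We calculate in Section \ref{ss:Triad} that the terms with $\zeta=0$ add up to $\alpha'Sy$. Together with \eqref{e:Ksmall}, this gives
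$$\big\|(1-K)G-K\Delta y-f+\proj\dv\big(y\otimes y+(\alpha+\alpha')y\big)\big\|_{-9/8}\le CN^{-1/12}\big(1+\|y\|_{3/4}+\|y\|_{L^\infty}^2\big).$$
On a test set, $K\Gamma$ is $O(N^{-1/3})$ in $C^{1/3}([0,T];L^\infty)$ and has its spectrum in $|k|\sim N$. By \eqref{e:Conv}, $\mcl I(K\dot\Gamma)$ is $O(N^{-1})$ in $L^\infty$, hence $O(N^{-1/4})$ in $X_T$. Finally $y(0)=u_0-U-Ku_0$, and $\|U\|_{-3/4}\le CN^{-1/12}$.

By \eqref{e:Duh}, Lemma \ref{l:Stab} applies to $y$, with $\alpha+\alpha'$ in place of $\alpha$ and $\delta'=CN^{-1/12}$, on every compact subinterval of the interval of existence. In particular $\|u_N(t)\|_{L^\infty}\le C_Nt^{-3/8}$, so $u_N$ exists on $[0,T]$ by Lemma \ref{l:Local}. Since $u_N=y+Ky+U$, it converges in $C([0,T];H^{-1})$ to the solution of $(L_{0,\alpha+\alpha'},f)$, uniformly on the test set. This proves Lemma \ref{l:First}.\qed

\subsection{A steady force from one Brownian motion}

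\begin{prop}\label{p:Noise}
Let $\mcl K\subset\Reg(A,f)$ be compact and let $\e>0$. For all large $N$ there are a divergence free trigonometric polynomial $g_N$ and a closed set $\Omega_N$ of paths on $[0,T]$ such that:
\begin{enumerate}
\item the spectrum of $g_N$ lies in $N<|k|\le2N$, $|g_N|\le CN$, and $\PP(\Omega_N)\to1$;
\item if $(u_0,\Gamma)\in\mcl K$ and $W\in\Omega_N$, then $(u_0,\Gamma+g_NW)\in\Reg(A,0)$, and the solution is within $\e$, in $C([0,T];H^{-1})$, of the solution of $(A,f)$ with data $(u_0,\Gamma)$.
\end{enumerate}
\end{prop}

Note that $\Omega_N$ does not depend on $\Gamma$. We may therefore use the same Brownian motion in all layers.

\begin{proof}
Let $v_1,\dots,v_6$ be the vectors $e_1,e_2,e_3,e_1+e_2,e_2+e_3,e_1+e_3$. Let $\xi_1,\dots,\xi_6$ now denote
$$(0,1,1),\quad(1,0,1),\quad(1,1,0),\quad(1,-1,0),\quad(0,1,-1),\quad(1,0,-1).$$
Then $\xi_i\perp v_i$, $|\xi_i|^2=2$, and the matrices $v_i\otimes v_i$ form a basis of $\Sym$. Since $f=\dv(\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T)$, we can write $f=-\proj\dv\sum_i\psi_i\,v_i\otimes v_i$ with smooth $\psi_i$. Put $\phi_i=M+\tilde\psi_i/(2M)$, where $\tilde\psi_i$ is a trigonometric polynomial close to $\psi_i$ in $C^2$ and $M$ is a large constant. Then
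$$\tilde f=-\proj\dv\sum_i\phi_i^2\,v_i\otimes v_i$$
is as close to $f$ in $L^\infty$ as we wish. We fix the $\phi_i$ so that $\|\mcl I(\tilde f-f)\|_{X_T}\le\delta'/2$, where $\delta'$ is given by Lemma \ref{l:Stab} for $\alpha=0$ and a sufficiently small multiple of $\e$. Define
$$V=\sqrt2\,\proj\sum_i\phi_i\,v_i\cos(N\xi_i\cdot x),\qquad g_N=2NV,\qquad\zeta(t)=2N\int_0^te^{-2N^2(t-s)}dW_s .$$
The field $V$ has a bounded number of modes, with bounded coefficients and with $|k|^2=2N^2+O(N)$.

Integration by parts gives $\sup_t|\zeta|\le CN^{1-2\theta}\|W\|_{C^\theta}$, and we take $\theta=0.49$. By It\^o's formula,
$$I(t):=\int_0^t(\zeta^2-1)\,ds=-\frac{\zeta(t)^2}{4N^2}+\frac1N\int_0^t\zeta\,dW .$$
Hence $\Omega_N=\{\sup_t|\zeta|\le N^{1/32},\ \sup_t|I|\le N^{-1/2}\}$ satisfies $\PP(\Omega_N)\to1$.

Let $W\in\Omega_N$ and $z=\mcl I(g_N\dot W)$. Then $z-\zeta V=\mcl I(\zeta(\Delta+2N^2)V)$, which is $O(N^{-1+1/32})$ in $L^\infty$. So $\|z\|_{-1/8}\le CN^{-1/16}$. Since $\xi_i\ne\pm\xi_j$ for $i\ne j$, we also have
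$$\Big\|z\otimes z-\zeta^2\sum_i\phi_i^2\,v_i\otimes v_i\Big\|_{-1/8}\le CN^{-1/16}.$$
Integrating by parts in time, $\|\mcl I((\zeta^2-1)\tilde f)\|_{X_T}\le CN^{-1/2}$. If $u_N$ is the maximal solution of $(A,0)$ with data $(u_0,\Gamma+g_NW)$, then $y=u_N-z$ satisfies the equation of Lemma \ref{l:Stab} with
$$\rho=-\mcl I\proj\dv(z\otimes y+y\otimes z+z\otimes z)-\mcl If .$$
By \eqref{e:Duh} and the bounds above, $\|\rho\|_{X_t}\le\delta'/2+CN^{-1/16}(1+\|y\|_{X_t})$. For large $N$, Lemmas \ref{l:Stab} and \ref{l:Local} give (2).
\end{proof}

\section{Proof of the main theorems}\label{s:Proof}

\subsection{Construction of the noise}
Fix $\delta<1$, $R_0$ and $T_0$. For $j\ge1$ put $T_j=T_0+j$ and $\mcl D_j=\mcl D(R_0+j)$, and let $\mcl D_0$ be as in Theorem \ref{t:Main2}. By the Arzel\`a-Ascoli theorem, $(u_0,F)\mapsto(u_0,\int_0^\cdot F)$ maps $\mcl D_j$ onto a test set in $\mcl Y_{T_j}$. For $j=0$ we use here Lemma \ref{l:Local}, which shows that the condition defining $\mcl D_0$ is closed.

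We construct by induction trigonometric polynomials $g^j$, sets $\mcl W_j$ of paths on $[0,T_j]$, and numbers $\e_j,\delta_j>0$, $m_j<n_j\le m_{j+1}$. We write $u^j$ for the solution of \eqref{e:SNS} with profile $g^j$. We start with $g^0=0$, with $\mcl W_0$ the set of all paths, and with $n_0=0$. For $j\ge1$ we require:
\begin{enumerate}
\item[(a)] $g^j-g^{j-1}$ has its spectrum in $2^{m_j}<|k|\le2^{m_j+1}$, and its norm in $H^{-1-\min(\delta,1/j)}$ is at most $\e_j$;
\item[(b)] $\mcl W_j$ is compact and bounded in $C^{1/3}$, and $\PP(\mcl W_j)\ge1-\e_j$;
\item[(c)] for data in $\mcl D_j$ and $W\in\mcl W_j$, $u^j$ is a strong solution on $[0,T_j]$;
\item[(d)] if moreover the data are in $\mcl D_{j-1}$ and $W|_{[0,T_{j-1}]}\in\mcl W_{j-1}$, then $\sup_{t\le T_{j-1}}|u^j-u^{j-1}|_{-1}\le\e_j$.
\end{enumerate}

Suppose that the stages before $j$ have been constructed, and set
\begin{equation}\label{e:Eps}
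\e_j=2^{-j}\min\Big(\delta,\ \min_{1\le i<j}2^{-4n_i}\delta_i\Big).
\end{equation}
Take a closed ball $\mcl W$ of $C^{1/3}([0,T_j])$ with $\PP(\mcl W)\ge1-\e_j/2$, and let $\mcl K$ be the test set of the pairs $(u_0,\int_0^\cdot F+g^{j-1}W)$ with data in $\mcl D_j$ and $W\in\mcl W$. We make three choices.

First, by Lemma \ref{l:Hyper} and (c) at stage $j-1$, we choose $\mu$ so small that the solution of $(L^\mu,0)$ is within $\e_j/3$ of $u^{j-1}$ on $[0,T_{j-1}]$, for data in $\mcl D_{j-1}$ and paths in $\mcl W_{j-1}$. Second, since $\mcl K\subset\Reg(L^\mu,0)$, Theorem \ref{t:Key} gives $f$ such that $(A,f)$ is regular on $\mcl K$ and within $\e_j/3$ of $(L^\mu,0)$. Third, we apply Proposition \ref{p:Noise} with $\e_j/3$ and $N=2^{m_j}$ large, $m_j\ge n_{j-1}$. Then $g^j=g^{j-1}+g_N$ and $\mcl W_j=\mcl W\cap\Omega_N$ satisfy (a)--(d); for (a) note that $|g_N|_{-s}\le CN^{1-s}$.

It remains to choose $\delta_j$ and $n_j$. Let $S^j_t(x,F,W)$ be the value at time $t$ of the strong solution with profile $g^j$ and initial value $x$. For data in $\mcl D_j$, $W\in\mcl W_j$ and $s\le T_j$, the states $u^j(s)$ form a compact subset of $H^3$. By compactness and Lemma \ref{l:Local}, there is $\delta_j>0$ such that $|x-u^j(s)|_3\le\delta_j$ implies
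\begin{equation}\label{e:Bclose}
|B(x)-B(u^j(s))|\le2^{-j},
\end{equation}
and, if $s,t\le T_j/2$,
\begin{equation}\label{e:Restart}
|S^j_t(x,F(s+\cdot),\theta_sW)-u^j(s+t)|_3\le2^{-j}.
\end{equation}
For $n>m_j$, let $X$ solve \eqref{e:Gal} with $g^j$ in place of $g$. The energy estimate for $r=X-\Pi_nu^j$ reads
$$\frac d{dt}|r|^2\le C|u^j|_2^2\big(|r|^2+|(1-\Pi_n)u^j|^2\big),\qquad r(0)=0 .$$
We can thus take $n=n_j>m_j$ so large that, for the same data and paths,
\begin{equation}\label{e:nj}
\sup_{t\le T_j}|(1-\Pi_{n_j})u^j|_3\le\delta_j/2,\qquad\sup_{t\le T_j}|X-u^j|\le2^{-j}.
\end{equation}
This completes the induction. By (a), $g=\lim_jg^j$ exists in $H^{-s}$ for all $s>1$, $|g|_{-1-\delta}\le\delta$, and
\begin{equation}\label{e:Dyadic}
\Pi_ng=g^j\qquad\text{for }m_j<n\le m_{j+1}.
\end{equation}

\subsection{Proof of Theorem \ref{t:Main1}}
Let $\Omega_0$ be the set of $W$ such that $W|_{[0,T_j]}\in\mcl W_j$ for all large $j$. By (b) and the Borel-Cantelli lemma, $\PP(\Omega_0)=1$. Fix $W\in\Omega_0$, $R$ and $T$.

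For large $j$ we have $\mcl D(R)\subset\mcl D_j$ and $T\le T_j$. By (c) and (d), the $u^j$ are then strong solutions on $[0,T]$ and converge in $C([0,T];H^{-1})$, uniformly on $\mcl D(R)$. Each is adapted and continuous in the data, and so is the limit $u$. By \eqref{e:Dyadic}, every $u_n$ with $n$ large is one of the $u^j$. This proves (1).

By \eqref{e:Eps}, $\sup_{t\le T_j}|u-u^j|_{-1}\le\sum_{i>j}\e_i\le2^{-4n_j}\delta_j/2$ for large $j$. Together with \eqref{e:nj} this yields
\begin{equation}\label{e:Recover}
\sup_{t\le T_j}|\Pi_{n_j}u-u^j|_3\le\delta_j .
\end{equation}
Hence $B(\Pi_{n_j}u)-B(u^j)\to0$ uniformly on $[0,T]$, by \eqref{e:Bclose}. All the linear terms in the integral equation for $u^j$ converge in $H^{-3}$, and (2) follows. Finally $\Pi_{n_j}g=g^j$, so (3) follows from \eqref{e:nj}.\qed

\subsection{Proof of Theorem \ref{t:Main2}}
For $x\in H^{-1}$ define
$$\Phi_t(x,F,W)=\lim_{j\to\infty}S^j_t(\Pi_{n_j}x,F,W)$$
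if the solutions on the right exist for large $j$ and converge in $H^{-1}$, and $\Phi_t=0$ otherwise. This is a measurable map. By \eqref{e:Recover} and \eqref{e:Restart}, $u(s+t)=\Phi_t(u(s),F(s+\cdot),\theta_sW)$ for $W\in\Omega_0$. Since $\theta_sW$ is a Brownian motion independent of the past, $u$ is a Markov process.

With probability at least $1-\sum_j\e_j\ge1-\delta$, we have $W|_{[0,T_j]}\in\mcl W_j$ for all $j\ge1$. On this event, (d) gives $\sup_{t\le T_0}|u-u^0|_{-1}\le\sum_j\e_j\le\delta$ for all data in $\mcl D_0$.\qed

\section{Appendix}

\subsection{Some calculus for triads and tensors}\label{ss:Triad}
We compute the non-oscillating part of $U\otimes K_2y+K_2y\otimes U$ from \eqref{e:K2}. The vectors $\xi_0,\xi_1,\xi_2$ of Step 1 are pairwise non-parallel. So the only triples in $\Xi$ with zero sum are $\pm\{\xi_0,\xi_1,\xi_2\}$, and the two signs contribute equally. All wave vectors are orthogonal to $e$, and $|\xi_1|=|\xi_2|$. Put
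$$\gamma=\xi_1\cdot U_{\xi_0}=-\xi_2\cdot U_{\xi_0}=-|\xi_1|^4/8 .$$
In \eqref{e:K2}, the pair $\{\xi_1,\xi_2\}$ gives zero. The pairs $\{\xi_0,\xi_1\}$ and $\{\xi_0,\xi_2\}$ give the amplitudes
$$-\gamma|\xi_1|^{-2}(\lambda_{\xi_0}+\lambda_{\xi_1})\,e\qquad\text{and}\qquad\gamma|\xi_1|^{-2}(\lambda_{\xi_0}+\lambda_{\xi_2})\,b\,e .$$
These are multiplied by $U_{\xi_2}=be$ and $U_{\xi_1}=e$ respectively. Symmetrizing and counting both signs, we obtain
$$-4\gamma|\xi_1|^{-2}(\lambda_{\xi_1}-\lambda_{\xi_2})\,b\,e\otimes e=-8\gamma|\xi_1|^{-4}(c\cdot Sy)\,b\,e\otimes e=\alpha'Sy .$$

\begin{lem}\label{l:Span}
Up to maps with values in $\R\,Id$, the following holds.
\begin{enumerate}
\item Every linear map $\R^3\to\Sym$ is a linear combination of maps $y\mapsto(c\cdot y)\,e\otimes e$ with orthogonal $e,c\in\Z^3\setminus\{0\}$.
\item $a_{\rm odd}$ is a linear combination of elementary tensors.
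\end{enumerate}
\end{lem}

\begin{proof}
For $c\in\Z^3\setminus\{0\}$, the matrices $e\otimes e$ with integer $e\perp c$ span, together with $Id$, all symmetric matrices having $c$ as an eigenvector.

(1) The span thus contains $(c\cdot y)\Sigma$ whenever $c$ is an eigenvector of $\Sigma$. With $c=e_k$ we get $y_k\,e_i\otimes e_i$ for all $i,k$, and $y_k(e_i\otimes e_j+e_j\otimes e_i)$ for distinct $i,j,k$. With $c=e_i\pm e_j$ we get $(y_i\pm y_j)(e_i\otimes e_j+e_j\otimes e_i)$. These maps form a basis.

(2) In the same way, the span contains $Z\mapsto(\xi\cdot Zm)\Sigma$ whenever $\xi$ is an integer eigenvector of $\Sigma$ and $m\perp\xi$. Put $e_\pm=e_1\pm e_2$. Then
$$D_2:Z=e_1\cdot Ze_2+e_2\cdot Ze_1,\qquad D_1:Z=\tfrac12(e_+\cdot Ze_-+e_-\cdot Ze_+).$$
Since $e_1,e_2$ are eigenvectors of $D_1$ and $e_\pm$ are eigenvectors of $D_2$, both terms of $a_{\rm odd}$ belong to the span.
\end{proof}

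\subsection{Proof of some technical lemmas}

\begin{proof}[Proof of Lemma \ref{l:Local}]
The field $v=u-\Gamma$ solves $\p_tv+Lu+B(u)=f$, and $L\Gamma\in C([0,T];H^2)$. The operator $L^\mu$ is a Fourier multiplier with $L^\mu\ge A$. For $L_{a,\alpha}$, commutators with derivatives are of lower order. In both cases $\Ll Lv,v\Rr_{H^m}\ge\frac14|v|_{m+1}^2-C_m|v|_m^2$ for integers $m\ge0$. Using $\|u\otimes u\|_{H^m}\le C\|u\|_{L^\infty}|u|_m$, we get
$$\frac d{dt}|v|_m^2+\frac14|v|_{m+1}^2\le C(1+\|u\|_{L^\infty}^2)(1+|v|_m^2)$$
for $m\le3$, and for all $m$ if $\Gamma$ is smooth. By Galerkin approximation this gives local existence, the first continuation criterion and smoothness. The same estimate for the difference of two solutions gives uniqueness, openness and continuity. If $\|u\|_{L^4}$ is bounded, then $|B(u)|\le C|u|_1^{1/4}|u|_2^{3/4}$. The $H^1$ estimate then closes, so $u\in L^2(H^2)\subset L^2(L^\infty)$ and the first criterion applies.
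\end{proof}

\begin{proof}[Proof of Lemma \ref{l:Hyper}]
Put $[v]^2=\Ll L^\mu v,v\Rr=|\nabla v|^2+\mu|\Delta_hv_h|^2$. Incompressibility gives $|\hat v_h(k)|^2\ge k_3^2|k|^{-2}|\hat v(k)|^2$, and
$$|k|^2+\mu|k_h|^4k_3^2|k|^{-2}\ge2\sqrt\mu\,|k_h|^2|k_3| .$$
Hence $\sum_k(1+|k_h|)^2(1+|k_3|)|\hat v(k)|^2\le C_\mu[v]^2$. By the embeddings $H^{1/2}(\T^2)\subset L^4$ and $H^{1/4}(\T)\subset L^4$ and the Cauchy-Schwarz inequality,
\begin{equation}\label{e:Lady}
\|v\|_{L^4}^2\le C\sum_k(1+|k_h|)(1+|k_3|)^{1/2}|\hat v(k)|^2\le C_\mu|v|\,[v].
\end{equation}
This is Ladyzhenskaya's two-dimensional inequality, with $[v]$ in place of $|\nabla v|$.

Let $v=u-\Gamma$. The energy estimate bounds $\sup_t|v|^2+\int[v]^2dt$. By \eqref{e:Lady},
$$|\Ll B(v),Av\Rr|\le|\nabla v|\sum_i\|\p_iv\|_{L^4}^2\le C_\mu|\nabla v|\sum_i|\p_iv|\,[\p_iv].$$
The terms of $\Ll B(v+\Gamma)+L^\mu\Gamma,Av\Rr$ containing $\Gamma$ are bounded by $C(1+|\nabla v|^2)$. Therefore
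$$\frac d{dt}|\nabla v|^2+\sum_i[\p_iv]^2\le C_\mu(1+|\nabla v|^2)^2 .$$
Since $\int|\nabla v|^2dt$ is bounded, Gronwall's inequality shows that $v\in L^2(H^2)\subset L^2(L^\infty)$. By Lemma \ref{l:Local} the solution exists on $[0,T]$.

Finally, let $u$ and $u^\mu$ solve $(A,0)$ and $(L^\mu,0)$ with the same data, and put $r=u^\mu-u$. Then
$$\frac12\frac d{dt}|r|^2+|\nabla r|^2+\mu|\Delta_hr_h|^2\le\|u\|_{L^\infty}|r|\,|\nabla r|+\mu|\Delta_hu_h|\,|\Delta_hr_h| .$$
So $\sup_t|r|^2\le C\mu$, where $C$ depends only on $T$ and $\sup_t|u|_2$.
\end{proof}

\end{document}
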